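\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{H^{1/2}}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\loc}{{\rm loc}}

\begin{document}

\title[Soliton resolution near multi-solitons]{Soliton resolution near multi-solitons for generalized Benjamin-Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\partial_tu+\partial_x(-|D|u+|u|^{p-1}u)=0$ for $p\ge2$, $p\ne3$. For every $p$ outside a discrete set, we describe all solutions that stay close in the energy space to a sum of $n$ well separated solitons, with arbitrary signs and arbitrary, possibly equal, speeds. The speeds converge, the distances tend to infinity, and the remainder tends to zero in $L^2(x>\nu t)$. For all but finitely many $p\in[2,3)$, we deduce the asymptotic stability of the soliton and of sums of solitons, including through collisions of solitons with the same sign and nearly equal speeds.
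\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
This paper concerns the long time behavior of real solutions of the generalized Benjamin-Ono equations
\begin{equation}\label{CP}
\partial_tu+\partial_x(-|D|u+f(u))=0,\qquad f(u)=|u|^{p-1}u,\quad p\ge2,
\end{equation}
where $|D|$ is the Fourier multiplier $|\xi|$ on $\R$. The mass and the energy are
$$M(u)=\frac12\int u^2,\qquad E(u)=\frac12\int\big||D|^{1/2}u\big|^2-\frac1{p+1}\int|u|^{p+1}.$$
The equation is $L^2$-subcritical for $p<3$ and $L^2$-supercritical for $p>3$. Its solitons are $\pm Q_c(x-ct)$, where $c>0$, $Q_c(x)=c^{1/(p-1)}Q(cx)$, and $Q>0$ is the even ground state of $|D|Q+Q=Q^p$, which is unique by \cite{FL,FLS}.

Since $Q$ decays only like $x^{-2}$, solitons with close speeds interact strongly. Lan and Wang \cite{LW} constructed, for $p>2$, $p\ne3$ and every $n\ge2$, a solution made of $n$ solitons with the same limiting speed and no radiation, at mutual distances of order $\sqrt t$. For $n=2$ and $p>3$, they also studied the uniqueness of this behavior among solutions without radiation. We ask what an \emph{arbitrary} solution does near a sum of solitons. The soliton resolution conjecture predicts that the solitons separate and leave the radiation behind. For $p>2$ this has been open even for one soliton.

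We use no Cauchy theory. A \emph{solution} is a weakly continuous map $t\mapsto u(t)\in\h$ which solves \eqref{CP} in the sense of distributions and satisfies Kato's identity
\begin{equation}\label{Kato}
\frac d{dt}\int\mu u^2=\int\mu_tu^2-T_\mu(u)+\frac{2p}{p+1}\int\mu_x|u|^{p+1},\qquad T_\mu(u)=([\partial_x|D|,\mu]u,u).
\end{equation}
Here $\mu$ is any weight that is $C^1$ in $t$, smooth in $x$, and bounded together with these derivatives. For $p\le4$, \eqref{Kato} follows from the other requirements (Appendix \ref{App}). For $p>4$, it holds for bounded solutions and their limits in $C([0,T],\h)$. Solutions conserve the mass, so they are continuous in time with values in $L^q$, $2\le q<\infty$.

\subsection{Main results}
Let $\LL=|D|+1-pQ^{p-1}$, and define the set of exceptional exponents
$$\E=\{p\ge2:\ \partial_x\LL\text{ has an eigenvalue in }i\R\setminus\{0\}\text{ on }L^2(\R)\}.$$

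\begin{theorem}[Resolution]\label{MT1}
Let $p\in[2,\infty)\setminus\E$, $p\ne3$. Let $n\ge1$, $\sigma_j\in\{\pm1\}$, $c_j^0>0$ and $\nu>0$. The following holds for $\delta>0$ small enough. Let $u$ be a solution on $[0,\infty)$ such that, for every $t\ge0$, there are points $y_j(t)$ with
\begin{equation}\label{near}
\Big\|u(t)-\sum_{j=1}^n\sigma_jQ_{c_j^0}(\cdot-y_j(t))\Big\|_{\h}\le\delta,\qquad y_j(t)-y_{j+1}(t)\ge\delta^{-1}.
\end{equation}
Then there are speeds $c_j^+=c_j^0+O(\delta)$ and $C^1$ functions $x_j$ such that, as $t\to+\infty$,
\begin{gather*}
\Big\|u(t)-\sum_{j=1}^n\sigma_jQ_{c_j^+}(\cdot-x_j(t))\Big\|_{L^2(x>\nu t)}\to0,\\
\dot x_j(t)\to c_j^+,\qquad x_j(t)-x_{j+1}(t)\to+\infty .
\end{gather*}
Moreover, $\int_0^\infty(x_j-x_{j+1})^{-3}\,dt\lesssim\delta$.
\end{theorem}

In particular, no travelling wave or breather stays close to a sum of two or more distant solitons. In the subcritical case, \eqref{near} can be deduced from an assumption on the initial data.

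\begin{theorem}[Asymptotic stability]\label{MT2}
Let $p\in[2,3)\setminus\E$ and $c_1^0\ge\dots\ge c_n^0>0$. Assume that $\sigma_j=\sigma_{j+1}$ whenever $c_j^0=c_{j+1}^0$. For every $\delta>0$ there is $\alpha>0$ with the following property. If
$$\Big\|u_0-\sum_{j=1}^n\sigma_jQ_{c_j^0}(\cdot-y_j)\Big\|_{\h}\le\alpha,\qquad y_j-y_{j+1}\ge\alpha^{-1},$$
then there is a global solution with $u(0)=u_0$ and $E(u(t))\le E(u_0)$. Every such solution satisfies \eqref{near}, and hence the conclusion of Theorem \ref{MT1} if $\delta$ is small.
\end{theorem}

For $n=1$, this is the asymptotic stability of the soliton in the energy space. When some $c_j^0$ coincide, the actual initial speeds may be in any order, so the solitons may catch up with each other and collide at a distance.

\begin{theorem}[Exceptional exponents]\label{MT3}
The set $\E$ has no accumulation point in $[2,\infty)$, and $2\notin\E$.
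\end{theorem}

Thus Theorem \ref{MT2} holds for all $p\ge2$ close to $2$, and for all but finitely many $p\in[2,3)$.

\begin{remark}
For the integrable equation $f(u)=u^2$, Kenig and Martel \cite{KM} proved the asymptotic stability of solitons and of sums with distinct speeds; see also \cite{GTT,BKV}. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for that equation. The linear Liouville theorem of \cite{KM} uses the explicit form of $Q$. The lack of a substitute is discussed in \cite{KMR,MP}.
\end{remark}

\begin{remark}
For generalized KdV equations, the following results are the closest.
\begin{enumerate}
\item Pego and Weinstein \cite{PW} proved asymptotic stability in weighted spaces, up to finitely many exponents. Theorem \ref{MT3} follows their idea of using analyticity in $p$.
\item Martel and Merle \cite{Ma,MM} treated all exponents, by a virial argument with the weight $-Q'/Q$. For \eqref{CP} this weight is not monotone.
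\item Sums of solitons with distinct speeds were treated in \cite{MMT}. Two strongly interacting solitons were studied in \cite{MM2,J}.
\end{enumerate}
Closing a virial estimate with a smoothing estimate for the linearized flow is the strategy of Cuccagna and Maeda \cite{CM}; see also \cite{CDM}.
\end{remark}

\begin{remark}
We expect that $\E$ is empty, but we do not prove it. Our argument does not decide whether a prescribed $p>2$ belongs to $\E$. We do not treat $p=3$, and we do not describe the radiation in the region $x<\nu t$.
\end{remark}

\subsection{Notations}
We write $(a,b)=\int a\bar b$, $\|\cdot\|=\|\cdot\|_{L^2}$, $\jb x=(1+x^2)^{1/2}$ and $L^2_s=\jb x^{-s}L^2$. We set
$$V_c=pQ_c^{p-1},\qquad \LL_c=|D|+c-V_c,\qquad \Lambda Q_c=\partial_cQ_c,$$
and omit the subscript when $c=1$. For $A\ge1$, let $g_A(x)=\jb{x/A}^{-3/4}$ and $\mu_A(x)=\int_0^xg_A^2$. Then $|\mu_A(x)|\le|x|$ and $\mu_A(\infty)=A\mu_1(\infty)$. We use the Hilbert norms
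$$\|\phi\|_A=\|g_A\phi\|_{\h},\qquad|\phi|_\loc=\|\jb x^{-7/8}\phi\|,\qquad\|\phi\|_*=\|\jb x^{-2}\phi\|_{H^{-2}}.$$
We have $|\phi|_\loc\le\|\phi\|_A$. A sequence with $\|\phi_m\|_{A_m}\le1$ is precompact for $|\cdot|_\loc$.

\subsection{Outline of the proof}
\subsubsection{Embedded eigenvalues}
A virial identity shows that eigenfunctions are simple and form a compact family. The pairs $(p,\omega)$ for which $i\omega$ is an eigenvalue form a real analytic set. Its curves can neither end nor turn back, so any curve would reach $p=2$, where there is no eigenvalue.

\subsubsection{Decay of the radiation}
A virial estimate at a large scale $A$ controls the radiation, up to local terms. With several solitons, the weight has size $A$ at the solitons. It then multiplies the exchange of mass between each soliton and the radiation, which has no sign. The key observation is that this exchange vanishes exactly for every time-harmonic solution of the linearized equation. By compactness and Plancherel's theorem in time, it is negligible even after multiplication by $A$. Unstable modes need no separate treatment.

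\subsubsection{Separation of the solitons}
The parameters obey a Calogero-Moser system with signs, up to integrable errors. This system has a Lyapunov functional for every choice of signs, because $\sum_{m\ge2}m^{-2}<1$.

\section{Properties of the ground state}
\subsection{The ground state and the linearized operator}
\begin{proposition}\label{P1}
Let $p>1$.
\begin{enumerate}
\item $Q$ decreases on $(0,\infty)$, $Q\asymp\jb x^{-2}$, $|Q^{(k)}|\lesssim\jb x^{-2-k}$, and $Q'(x)=-2\kappa_0x^{-3}+O(x^{-4})$ at infinity, with $\kappa_0>0$.
\item $\LL$ has exactly one negative eigenvalue, with an even eigenfunction, and $\ker\LL$ is spanned by $Q'$. The function $Q$ is the only positive even solution in $\h$ whose linearized operator has exactly one negative eigenvalue.
\item $\LL Q=-(p-1)Q^p$, $\LL\Lambda Q=-Q$, and
$$(Q,\Lambda Q)=\frac{3-p}{2(p-1)}\|Q\|^2,\qquad\int\Lambda Q=\frac{2-p}{p-1}\int Q.$$
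\item $\LL\ge0$ on odd functions and on $\{Q^p\}^\perp$. If $p<3$, then $\LL\ge0$ on $\{Q\}^\perp$, and $(\LL\phi,\phi)\gtrsim\|\phi\|_{\h}^2$ on $\{Q,Q'\}^\perp$.
\end{enumerate}
\end{proposition}

The monotonicity and size of $Q$, and (2), are proved in \cite{FL,FLS}. We have $Q=\mathsf G*Q^p$, with $\mathsf G(x)=\frac1\pi\int_0^\infty\frac{te^{-t}}{t^2+x^2}\,dt$. The other statements in (1) follow by differentiating this formula, letting the derivatives fall on $\mathsf G$ in the region $|y|<|x|/2$ and on $Q^p$ elsewhere; see also \cite[Proposition 2.1]{LW}. Property (3) is a computation, and (4) follows from (2) and (3).

\begin{lemma}\label{Lan}
Let $X$ be the space of even continuous functions with $\sup\jb x^2|h|<\infty$. The map $(p,c)\mapsto Q_c\in X$ is real analytic for $p>1$, $c>0$. Consequently, $(p,c)\mapsto V_c\in X$ is real analytic for $p>2$, and $Q^p$, $xQ$, $\Lambda Q$, $V$, $V'$, $(xV)'$ depend continuously in $L^2$ on $p\in[2,\infty)$.
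\end{lemma}
\begin{proof}
The kernel of $(|D|+c)^{-1}$ is integrable and asymptotic to a multiple of $x^{-2}$. So this operator is bounded on $X$, and it is analytic in $c$ by the Neumann series. Fix $(p_0,c_0)$. Writing $q=Q_{c_0}(1+z)$ with $\|z\|_{L^\infty}<1/2$, we see that $(p,q)\mapsto q^p\in X$ is analytic near $(p_0,Q_{c_0})$.

We apply the analytic implicit function theorem to $q-(|D|+c)^{-1}q^p=0$. The derivative $I-(|D|+c_0)^{-1}V_{c_0}$ is a compact perturbation of the identity, by the Arzel\`a-Ascoli theorem. It is injective on $X$ because $Q'$ is odd. We obtain an analytic branch of positive even solutions $q$. Their linearized operators are close to $\LL_{c_0}$ and have $q'$ in their kernel, so they have exactly one negative eigenvalue. Hence $q=Q_c$.

For the last statement, use $Q'=\partial_x(|D|+1)^{-1}Q^p$, $V'=p(p-1)Q^{p-2}Q'$ and $(xV)'=p(p-1)^2Q^{p-2}\Lambda Q$.
\end{proof}

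\subsection{Two lemmas on the dispersion}
The first lemma is a variant of the commutator estimates of \cite{KM,KMR}.

\begin{lemma}\label{Lcomm}
For $\phi\in\h$ and $A\ge1$,
$$T_{\mu_A}(\phi)=2\big\||D|^{1/2}(g_A\phi)\big\|^2+O\big(A^{-1}\|g_A\phi\|^2\big).$$
\end{lemma}
\begin{proof}
In the sense of finite parts, $|D|$ and $\partial_x|D|$ have the kernels $-\frac1\pi(x-y)^{-2}$ and $\frac2\pi(x-y)^{-3}$. Hence $[\partial_x|D|,\mu_A]-2g_A|D|g_A$ has the kernel $-\frac2\pi g_A(x)k_A(x,y)g_A(y)$, where
$$k_A(x,y)=\frac1{(x-y)^2}\bigg(\frac{\mu_A(x)-\mu_A(y)}{(x-y)g_A(x)g_A(y)}-1\bigg)=A^{-2}k_1\Big(\frac xA,\frac yA\Big).$$
The bracket is symmetric and vanishes on the diagonal, so it vanishes there to second order. Let $|y|\le|x|$. If $|x-y|\le\jb x/2$, Taylor's formula gives $|k_1|\lesssim\jb x^{-2}$. Otherwise $|k_1|\lesssim\jb x^{-3/2}$, since $\mu_1$ is bounded. Thus $k_1\in L^2(\R^2)$, and $k_A$ has Hilbert-Schmidt norm $O(A^{-1})$.
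\end{proof}

The symbol $\Omega_c(\xi)=\xi(|\xi|+c)$ is an increasing bijection of $\R$.

\begin{lemma}\label{Lode}
Let $\phi\in L^2_{-1}$, $F\in L^2_1$, $\omega=\Omega_c(\xi_0)$, and $i\omega\phi=\partial_x((|D|+c)\phi-F)$. Then
\begin{equation}\label{ode}
-i\phi'-\xi_0\phi=b(D)F,\qquad b(\xi)=\frac{\xi(\xi-\xi_0)}{\Omega_c(\xi)-\Omega_c(\xi_0)}.
\end{equation}
The symbol $b$ is real, bounded and Lipschitz. Hence $b(D)F\in L^2_1\subset L^1$, and $e^{-i\xi_0x}\phi$ is bounded with limits at $\pm\infty$.
\end{lemma}
\begin{proof}
We have $(\Omega_c-\omega)\hat\phi=\xi\hat F$, with $\hat\phi\in H^{-1}$ and $\hat F\in H^1$. The function $(\Omega_c(\xi)-\omega)/(\xi-\xi_0)=\int_0^1\Omega_c'(\xi_0+s(\xi-\xi_0))\,ds$ is Lipschitz and comparable to $\jb\xi$. We may therefore divide by it.
\end{proof}

\section{The linearized flow on the imaginary axis}
Let $\mathcal Z$ be the set of $(p,\omega)\in[2,\infty)\times(0,\infty)$ such that $i\omega$ is an eigenvalue of $\partial_x\LL$ on $L^2$. By complex conjugation, $\E$ is the projection of $\mathcal Z$ on the first variable.

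\subsection{Properties of the eigenfunctions}
Following \cite{Ma,KM}, we use the dual variable $v=\LL u$ and the operator
$$B=2|D|+1-(xV)'=\LL+|D|+|xV'|.$$

\begin{lemma}\label{Leig}
Let $(p,\omega)\in\mathcal Z$, let $u$ be an eigenfunction, and let $v=\LL u$. Then $v\in H^\infty$, $v'=i\omega u$, $\LL v'=i\omega v$, and:
\begin{enumerate}
\item $(Bv,v)=0$, $(v,\Lambda Q)=0$ and $(v,v')\ne0$.
\item The eigenspace is one-dimensional, and we can normalize $v=Q+h$ with $(h,Q^p)=0$. Then $\|h\|_{\h}\le C\min(1,\omega)$, where $C$ is locally bounded in $p$.
\item $p\ne2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Iterating \eqref{ode} with $F=Vu$ gives $u\in H^\infty$. The equations for $v$ follow.

(1) We have
$$0=-2\operatorname{Re}(\LL v',\mu_Av)=T_{\mu_A}(v)+\int\big(\mu_A(1-V)\big)'|v|^2.$$
Letting $A\to\infty$ and using Lemma \ref{Lcomm}, we get $(Bv,v)=0$. Next, $(v,\Lambda Q)=-(u,Q)$, and $i\omega(u,Q)=-(u,\LL Q')=0$.

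The even and odd parts of $u$ satisfy $i\omega u_o=\partial_x\LL u_e$ and $i\omega u_e=\partial_x\LL u_o$. Pairing the first equation with $\LL u_o$ gives $(\LL u_o,u_o)=(\LL u_e,u_e)$. If this number were zero, $u_o$ would be a multiple of $Q'$, and the two equations would give $u=0$. So $(v,v')=-i\omega(\LL u,u)\ne0$.

(2) Let $(h,Q^p)=0$. Proposition \ref{P1}(4) gives $(Bh,h)\ge\||D|^{1/2}h\|^2$. By the Gagliardo-Nirenberg inequality, we also have
$$(Bh,h)\ge\|h\|^2-\int V|h|^2\ge\|h\|^2-C\|V\|\,\|h\|\,\big\||D|^{1/2}h\big\|.$$
Hence $(Bh,h)\gtrsim\|h\|_{\h}^2$. By (1), no eigenfunction has $(v,Q^p)=0$. This gives simplicity and the normalization.

From $\LL Q'=0$ we get $BQ=\partial_x\LL(xQ)$. Thus $(Q,BQ)=0$ and
$$(h,BQ)=(v,BQ)=-i\omega(v,xQ)=-i\omega(h,xQ).$$
Since $(Bh,h)=-2\operatorname{Re}(h,BQ)$, we obtain $\|h\|_{\h}\lesssim\min(\|BQ\|,\omega\|xQ\|)$. The constants are locally bounded by Lemma \ref{Lan}.

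(3) Let $p=2$. Then $Q=2/(1+x^2)$, $V=2Q$, $\Lambda Q=Q+xQ'$, $(Q,\Lambda Q)=\pi$ and $\int|xQ'|=2\pi$. Put $s=(v,Q)=-(v,xQ')$. Since $v-\frac s\pi\Lambda Q$ is orthogonal to $Q$, we have $(\LL v,v)\ge-|s|^2/\pi$. The Cauchy-Schwarz inequality gives $\int|xV'||v|^2\ge|s|^2/\pi$. Hence $(Bv,v)\ge\||D|^{1/2}v\|^2>0$, contradicting (1).
\end{proof}

\begin{lemma}\label{Lcomp}
Let $(p_m,\omega_m)\in\mathcal Z$ and $p_m\to p$. Along a subsequence, $\omega_m\to\omega$ with $(p,\omega)\in\mathcal Z$, and the normalized functions $v_m$ converge in $\h$ to the normalized function $v$ of $(p,\omega)$.
\end{lemma}
\begin{proof}
By Lemma \ref{Leig}(2), we may assume $v_m\rightharpoonup v$ in $\h$. We have $(v,Q^p)=\int Q^{p+1}$, so $v\ne0$. Testing the equation of $v_m$ against a fixed function shows that $\omega_m$ is bounded. Thus we may assume $\omega_m\to\omega\ge0$, and $\LL v'=i\omega v$.

Suppose $\omega=0$. Then $h_m\to0$ and $v=Q$, so $(Q,\Lambda Q)=0$ and $p=3$. Moreover, $h_m/\omega_m$ has a weak limit $k\in\h$ along a subsequence, and $\LL k'=iQ$. Hence $k'=-i\Lambda Q+\kappa Q'$ for some constant $\kappa$. Since $k\in L^2$, this forces $\int\Lambda Q=0$, that is, $p=2$. This contradiction shows that $\omega>0$.

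Now $u=v'/(i\omega)$ satisfies $\LL u=v$, so it lies in $L^2$ and is an eigenfunction. We have $|v_m|^2\rightharpoonup|v|^2$ in $L^2$. The identity $(Bv,v)=0$, for $v_m$ and for $v$, then shows that $((2|D|+1)v_m,v_m)\to((2|D|+1)v,v)$. So the convergence is strong.
\end{proof}

\subsection{Proof of Theorem \ref{MT3}}
By Lemmas \ref{Leig} and \ref{Lcomp}, $\E$ is closed and $2\notin\E$.

\smallskip\noindent\textbf{Step 1:} Near each of its points, $\mathcal Z$ meets each line $\{p=\text{const}\}$ at most once.

Otherwise there are points $(p_m,\omega_m)$, $(p_m,\tilde\omega_m)\in\mathcal Z$, with $\omega_m\ne\tilde\omega_m$, which converge to the same point of $\mathcal Z$. Integration by parts gives $(\omega_m-\tilde\omega_m)(\LL u_m,\tilde u_m)=0$, so $(v_m,\tilde v_m')=0$. By Lemma \ref{Lcomp}, we get $(v,v')=0$ in the limit. This contradicts Lemma \ref{Leig}(1).

\smallskip\noindent\textbf{Step 2:} For $p>2$, $\mathcal Z$ is locally the zero set of a real analytic function.

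Write $\omega=(1+c)/c^2$, which is an analytic change of variable on $(0,\infty)$. By scaling, $(p,\omega)\in\mathcal Z$ if and only if $i\Omega_c(1)$ is an eigenvalue of $\partial_x\LL_c$. For $\xi_0=1$, the symbol in \eqref{ode} is
$$b_c(\xi)=\xi\Big(c+\frac{\xi|\xi|-1}{\xi-1}\Big)^{-1}.$$
It is analytic in $c$ with values in $W^{1,\infty}$. The operator $\mathcal Jr(x)=i\int_{-\infty}^xe^{i(x-y)}r(y)\,dy$ is Hilbert-Schmidt from $L^2_1$ to $L^2_{-1}$. By Lemma \ref{Lan},
$$K(p,c)=\mathcal J\,b_c(D)\,V_c$$
is a real analytic family of compact operators on $L^2_{-1}$. We claim that $(p,\omega)\in\mathcal Z$ if and only if $I-K(p,c)$ is not injective. Step 2 then follows by a Lyapunov-Schmidt reduction to a finite determinant.

An eigenfunction $u\in L^2$ satisfies \eqref{ode} and tends to zero at $-\infty$, so $u=Ku$. Conversely, let $u=Ku$, and put $F=V_cu$ and $r=b_c(D)F$. Then $-iu'-u=r$ and $u(-\infty)=0$, so
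$$\lim_{x\to+\infty}|u(x)|^2=-2\operatorname{Im}(r,u).$$
The symbol $\tilde b(\xi)=(b_c(\xi)-b_c(1))/(\xi-1)$ is real, bounded and Lipschitz. Integration by parts gives
$$(r,u)=b_c(1)(F,u)+(\tilde b(D)F,b_c(D)F),$$
and both terms are real. Hence $u(+\infty)=0$ and $|u(x)|\le\int_{|y|>|x|}|r|$. By Hardy's inequality, $u\in L^2$. Reversing the proof of Lemma \ref{Lode} shows that $u$ solves the eigenvalue equation. This argument is in the spirit of \cite{Ag}.

\smallskip\noindent\textbf{Step 3:} Conclusion.

Let $p_0$ be an accumulation point of $\E$. Then $p_0>2$. By Lemma \ref{Lcomp}, $\mathcal Z$ has a non-isolated point $(p_0,\omega_0)$. By Step 1, the analytic function of Step 2 does not vanish identically near this point. The Newton-Puiseux theorem then provides an injective analytic arc $s\mapsto(p(s),\omega(s))\in\mathcal Z$, defined for $|s|<s_0$, which passes through $(p_0,\omega_0)$ at $s=0$. By Step 1, $p(s)$ is injective near $0$. Hence $\E$ contains a neighborhood of $p_0$.

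The set of accumulation points of $\E$ is therefore open and closed in $[2,\infty)$. It does not contain $2$, so it is empty.\qed

\subsection{A uniform estimate}
For $c>0$, define
$$\beta_c(\phi)=\frac{(\phi,V_c'Q_c')}{\|Q_c'\|^2},\qquad\A_c\phi=\partial_x\LL_c\phi+\beta_c(\phi)Q_c',\qquad\PP_c(\phi)=\int V_c'|\phi|^2.$$
The form $\PP_c$ measures the exchange of mass between the soliton and the radiation. The factor $A$ in front of it in the next estimate is essential.

\begin{proposition}\label{Pres}
Let $p\in[2,\infty)\setminus\E$, $p\ne3$, $c>0$ and $\eta>0$. For every sufficiently large $A$ there is $C_A$ such that, for all $\omega\in\R$ and all $\phi$ with $\|\phi\|_A<\infty$,
$$|\phi|_\loc^2+A|\PP_c(\phi)|\le\eta\|\phi\|_A^2+C_A\Big(\|(i\omega-\A_c)\phi\|_*^2+|(\phi,Q_c)|^2+|(\phi,Q_c')|^2\Big).$$
\end{proposition}
\begin{proof}
We omit the subscript $c$. Call $\phi\in L^2_{-1}$ \emph{exact} if $\A\phi=i\omega\phi$ for some real $\omega$, and $(\phi,Q)=(\phi,Q')=0$. The quantities $\PP(\phi)$, $(\phi,Q)$, $(\phi,Q')$, and $(\A\phi,\varphi)$ for $\varphi\in C_c^\infty$, are continuous for $|\cdot|_\loc$.

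\smallskip\noindent\textbf{Step 1:} If $\phi$ is exact, then $\PP(\phi)=0$.

Apply Lemma \ref{Lode} with $F=V\phi-\beta(\phi)Q$. It gives
$$(-i\phi',F)=\xi_0(\phi,F)+(b(D)F,F).$$
The right side is real, since $(\phi,Q)=0$. Hence $\operatorname{Re}(\phi',F)=0$. Since $(\phi,Q')=0$, we have $\operatorname{Re}(\phi',F)=-\frac12\PP(\phi)$.

\smallskip\noindent\textbf{Step 2:} For $A$ large, every exact $\phi$ satisfies $|\phi|_\loc^2\le\frac\eta2\|\phi\|_A^2$.

Otherwise there are $A_m\to\infty$ and exact $\phi_m$ with $\|\phi_m\|_{A_m}=1$ and $|\phi_m|_\loc^2\ge\eta/2$. A subsequence converges for $|\cdot|_\loc$ to some $\phi\ne0$. This limit belongs to $\h$, being the weak limit of $g_{A_m}\phi_m$. The frequencies $\omega_m$ are bounded, because $\omega_m(\phi_m,\varphi)=O(1)$ for each test function $\varphi$. So $\phi$ is exact, with some frequency $\omega$.

If $\omega\ne0$, then $u=\phi-\beta(\phi)Q'/(i\omega)$ solves $\partial_x\LL u=i\omega u$, so $u=0$ because $p\notin\E$. If $\omega=0$, then $\LL\phi=-\beta(\phi)Q$. In both cases $\phi$ is a combination of $\Lambda Q$ and $Q'$. Since $(Q,\Lambda Q)\ne0$, the orthogonality conditions give $\phi=0$, a contradiction.

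\smallskip\noindent\textbf{Step 3:} Conclusion.

Fix $A$ as in Step 2, and suppose that no constant $C_A$ works. Then there are $\omega_m$ and $\phi_m$ with $\|\phi_m\|_A=1$ and $|\phi_m|_\loc^2+A|\PP(\phi_m)|\ge\eta$, for which the last bracket tends to zero. As in Step 2, a subsequence converges to an exact $\phi$. It satisfies $\|\phi\|_A\le1$ and $|\phi|_\loc^2+A|\PP(\phi)|\ge\eta$. This contradicts Steps 1 and 2.
\end{proof}

\section{Modulation argument}\label{S4}
\subsection{Geometrical decomposition}
Fix $p\ge2$ with $p\ne3$, and fix $\sigma_j$ and $c_j^0$. Let $u$ be a solution on $[0,T]$ which satisfies \eqref{near} with the $L^2$ norm in place of the $\h$ norm. Since $(Q,\Lambda Q)\ne0$, the usual application of the implicit function theorem (see \cite{MMT}) gives $C^1$ functions $c_j$, $x_j$ with $|c_j-c_j^0|+|x_j-y_j|\lesssim\delta$, such that
\begin{equation}\label{orth}
u=R+\e,\quad R=\sum_jR_j,\quad R_j=\sigma_jQ_{c_j}(\cdot-x_j),\quad(\e,R_j)=(\e,\partial_xR_j)=0.
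\end{equation}
Put $x_{jk}=x_j-x_k$ and $d=\min_jx_{j,j+1}$, with $d=\infty$ if $n=1$. In Sections \ref{S4} and \ref{S5} we assume only that
$$\Theta=\sup_{[0,T]}\Big(\|\e\|_{L^2}+\|\e\|_{L^{2p}}+\sum_j|c_j-c_j^0|+d^{-1}\Big)$$
is small. Constants do not depend on $T$. They do not depend on $A$ unless indicated. Let
$$\phi_j=\e(\cdot+x_j),\qquad\ell^2=\sum_j|\phi_j|_\loc^2,\qquad\N^2=\sum_j\|\phi_j\|_A^2,\qquad w=\sum_j\jb{x-x_j}^{-2}.$$

With $m_j=\dot x_j-c_j$ and $S_j=\sigma_j\Lambda Q_{c_j}(\cdot-x_j)$, the equation of $\e$ is
\begin{equation}\label{eqe}
\partial_t\e=\partial_x\big(|D|\e-f'(R)\e-N-G\big)+\sum_j\big(m_j\partial_xR_j-\dot c_jS_j\big),
\end{equation}
where $N=f(R+\e)-f(R)-f'(R)\e$ and $G=f(R)-\sum_jf(R_j)$. Since $f'$ is locally Lipschitz,
\begin{equation}\label{GN}
|G|+|G_x|\lesssim d^{-2}w,\qquad|f'(R)-f'(R_j)|\lesssim\sum_{k\ne j}|R_k|,\qquad|N|\lesssim\e^2+|\e|^{p+1}.
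\end{equation}
By H\"older's and Sobolev's inequalities, for every $z\in\R$,
\begin{equation}\label{Sob}
\int g_A^2(\cdot-z)\big(|\e|^{5/2}+|\e|^{p+1}\big)\lesssim\Theta^{1/2}\|\e(\cdot+z)\|_A^2.
\end{equation}
We also have
\begin{equation}\label{wN}
\int w|\e|\lesssim\ell,\qquad\int w|N|\lesssim\min\big(\Theta\ell,\ \ell^2+\Theta^{1/2}\N^2\big).
\end{equation}

\subsection{Modulation estimates}
We write $\A_j$ and $\PP_j$ for $\A_{c_j^0}$ and $\PP_{c_j^0}(\phi_j)$.

\begin{proposition}\label{Pmod}
There are constants $\gamma_{jk}>0$, depending only on $p$, $c_j^0$ and $c_k^0$, such that
\begin{gather}
|m_j|\lesssim\ell+d^{-2},\qquad|\dot c_j|\lesssim\min(\Theta\ell,\N^2)+d^{-3},\label{mod1}\\
\frac d{dt}M(Q_{c_j})=\sum_{k\ne j}\frac{\gamma_{jk}\sigma_j\sigma_k}{x_{jk}^3}+O(\N^2+\Theta d^{-3}),\label{mod2}\\
\|\partial_t\phi_j-\A_j\phi_j\|_*+|(\phi_j,Q_{c_j^0})|+|(\phi_j,Q_{c_j^0}')|\lesssim\Theta\ell+d^{-2},\label{mod3}\\
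(N,\partial_xR_j)=\tfrac12\PP_j+O(\Theta^{1/2}\N^2).\label{mod4}
\end{gather}
\end{proposition}
\begin{proof}
\textbf{Step 1:} The interaction force.

For $|x-x_j|<d/2$, we have $G=f'(R_j)(R-R_j)+O(d^{-4})$. Elsewhere $|\partial_xR_j|\lesssim d^{-3}$, and both $G$ and $f'(R_j)(R-R_j)$ are $O(d^{-2})$ in $L^1$. Therefore
\begin{align*}
(G,\partial_xR_j)&=-\sum_{k\ne j}\sigma_j\sigma_k\int Q_{c_j}^p(y)\,Q_{c_k}'(y+x_{jk})\,dy+O(d^{-4})\\
&=\sum_{k\ne j}\frac{\gamma_{jk}\sigma_j\sigma_k}{x_{jk}^3}+O(\Theta d^{-3}),
\end{align*}
where $\gamma_{jk}=2\kappa_0(c_k^0)^{\frac1{p-1}-2}\int Q_{c_j^0}^p$. For the second equality, we used the expansion of $Q'$ for $|y|<|x_{jk}|/2$, and $Q^p\lesssim\jb y^{-4}$ elsewhere.

\smallskip\noindent\textbf{Step 2:} The parameters.

Differentiate the orthogonality conditions in \eqref{orth}. Use $\LL_cQ_c'=0$, $\LL_cQ_c''=V_c'Q_c'$, \eqref{GN} and \eqref{wN}. This gives
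\begin{align*}
\dot c_j(S_j,R_j)&=(N+G,\partial_xR_j)+O\Big(d^{-2}\ell+d^{-2}\sum_k|m_k|+\Theta\sum_k|\dot c_k|\Big),\\
\sigma_jm_j&=\beta_{c_j^0}(\phi_j)+O\Big(\Theta\ell+d^{-2}+\Theta\sum_k(|m_k|+|\dot c_k|)\Big).
\end{align*}
Here $|(S_j,R_j)|\gtrsim1$ and $\dot c_j(S_j,R_j)=\frac d{dt}M(Q_{c_j})$. Absorbing the last terms, we obtain \eqref{mod1}, \eqref{mod2} and
\begin{equation}\label{beta}
\sigma_jm_j=\beta_{c_j^0}(\phi_j)+O(\Theta\ell+d^{-2}).
\end{equation}

\smallskip\noindent\textbf{Step 3:} Proof of \eqref{mod3}.

By \eqref{eqe}, $\partial_t\phi_j-\A_j\phi_j$ is the translate of
\begin{multline*}
\partial_x\Big[\big(\dot x_j-c_j^0+V_{c_j^0}(\cdot-x_j)-f'(R)\big)\e-N-G\Big]\\
+\sum_k\big(m_k\partial_xR_k-\dot c_kS_k\big)-\beta_{c_j^0}(\phi_j)Q'_{c_j^0}(\cdot-x_j).
\end{multline*}
We estimate the first line by $\|\partial_xF\|_*\lesssim\int\jb x^{-2}|F|$, together with \eqref{GN}, \eqref{wN} and $|\dot x_j-c_j^0|\lesssim\Theta$. We estimate the second line by \eqref{mod1} and \eqref{beta}. The two scalar products are $O(\Theta\ell)$ by \eqref{orth}.

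\smallskip\noindent\textbf{Step 4:} Proof of \eqref{mod4}.

For bounded $a\ne0$, we have $|a|^{1/2}|f''(a+b)-f''(a)|\lesssim|b|^{1/2}+|b|^{p-1}$, as one sees by separating the cases $|b|\le|a|/2$ and $|b|>|a|/2$. Moreover, $|\partial_xR_j|\lesssim|R_j|^{1/2}\jb{x-x_j}^{-2}$. Taylor's formula then gives
$$\big|N-\tfrac12f''(R_j)\e^2\big|\,|\partial_xR_j|\lesssim\jb{x-x_j}^{-2}\big(|R-R_j|^{1/2}\e^2+|\e|^{5/2}+|\e|^{p+1}\big).$$
We have $|R-R_j|^{1/2}\lesssim d^{-1/2}\jb{x-x_j}^{1/2}$. By \eqref{Sob}, the integral of the right side is $O(\Theta^{1/2}\N^2)$. Finally, $f''(R_j)\partial_xR_j=V'_{c_j^0}(\cdot-x_j)+O(\Theta w)$.
\end{proof}

\section{Resolution near multi-solitons}\label{S5}
In this section we assume in addition that $p\notin\E$.

\subsection{Decay of the radiation}
For a weight $\mu$ as in \eqref{Kato}, we have
\begin{multline}\label{vir}
\frac d{dt}\int\mu\e^2=\int\mu_t\e^2-T_\mu(\e)+2\int\mu_x\Gamma-2\int\mu NR_x-2\int\mu\e G_x\\
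+2\sum_j\big(\mu\e,\,m_j\partial_xR_j-\dot c_jS_j\big),
\end{multline}
where
$$\Gamma=\e\big(f(R+\e)-f(R)\big)-\int_0^\e\big(f(R+s)-f(R)\big)\,ds,\qquad|\Gamma|\lesssim w\e^2+|\e|^{p+1}.$$
For smooth $u$, this follows from \eqref{eqe} by integration by parts. It holds for our solutions as well. Indeed, in $\int\mu\e^2=\int\mu u^2-2\int\mu uR+\int\mu R^2$, the first term is governed by \eqref{Kato}, and the second by \eqref{CP} tested against a smooth function. The resulting expressions are continuous on $\h$.

\begin{proposition}\label{Pdecay}
If $A$ is large enough and $\Theta$ is small enough depending on $A$, then
$$\int_0^T\N^2\,dt\le C_A\Big(\Theta^2+\int_0^Td^{-4}\,dt\Big).$$
\end{proposition}
\begin{proof}
\textbf{Step 1:} A virial estimate.

Take $\mu=\sum_k\mu_A(x-x_k(t))$ in \eqref{vir}. Since $\dot x_k\ge c_k^0/2$, Lemma \ref{Lcomm} gives, for $A$ large,
$$\int\mu_t\e^2-T_\mu(\e)\le-2\lambda\N^2,$$
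with $\lambda>0$ independent of $A$. By \eqref{Sob}, $\int\mu_x|\Gamma|\lesssim\ell^2+\Theta^{1/2}\N^2$.

For each $j$, write
$$\mu=\mu_A(x-x_j)+a_j+r_j,\qquad a_j=(n+1-2j)\mu_A(\infty).$$
Then $|r_j|\le C_Ad^{-1/2}\jb{x-x_j}^{1/2}$. So, if $\Theta$ is small depending on $A$, we have $|(\mu-a_j)\partial_xR_j|\lesssim w$ with a constant independent of $A$. By \eqref{wN} and \eqref{mod4},
$$2\int\mu N\partial_xR_j=a_j\PP_j+O(\ell^2)+O_A(\Theta^{1/2}\N^2).$$
By \eqref{orth} and \eqref{mod1},
$$|m_j(\mu\e,\partial_xR_j)|=|m_j((\mu-a_j)\e,\partial_xR_j)|\lesssim\ell^2+d^{-4}.$$
The terms containing $G_x$ and $\dot c_j$ are bounded by $C_A(\Theta\ell+d^{-2})\ell$. Altogether,
\begin{equation}\label{vir2}
\frac d{dt}\int\mu\e^2\le-\lambda\N^2+C_0\ell^2-\sum_ja_j\PP_j+C_Ad^{-4},\qquad|a_j|\le C_0A,
\end{equation}
with $C_0$ independent of $A$.

\smallskip\noindent\textbf{Step 2:} The local terms.

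Fix $\eta=\lambda/(4C_0)$, and take $A$ so large that Proposition \ref{Pres} applies for each $c_j^0$. Let $\zeta(t)=\min(1,t,T-t)$ on $[0,T]$, and $\zeta=0$ elsewhere. Then
$$(\partial_t-\A_j)(\zeta\phi_j)=\zeta(\partial_t\phi_j-\A_j\phi_j)+\zeta'\phi_j.$$
Apply Proposition \ref{Pres} to the Fourier transform in time of $\zeta\phi_j$, and integrate in $\omega$. By Plancherel's theorem and \eqref{mod3},
$$\int\zeta^2\ell^2\,dt+A\sum_j\Big|\int\zeta^2\PP_j\,dt\Big|\le(\eta+C_A\Theta^2)\int_0^T\N^2\,dt+C_A\Big(\Theta^2+\int_0^Td^{-4}\,dt\Big).$$
Here we used that $\zeta'$ is supported in a set of measure at most $2$, and that $\|\phi_j\|_*\lesssim\Theta$. Since $\ell^2+|\PP_j|\lesssim\Theta^2$, we may replace $\zeta$ by $1_{[0,T]}$ on the left, at the cost of $C_A\Theta^2$.

It remains to integrate \eqref{vir2} on $[0,T]$, using $|\int\mu\e^2|\le C_A\Theta^2$, and to absorb the multiples of $\int\N^2$.
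\end{proof}

From now on $A$ is fixed, and constants may depend on it.

\subsection{Separation of the solitons}
A \emph{cluster} is a maximal set $J$ of consecutive indices on which $c_j^0$ is constant. Let $\rho(t)$ be the smallest gap $x_{k,k+1}$ with $c_k^0\ne c_{k+1}^0$, and let $\rho=\infty$ if there is none. Each such gap is at least $\Theta^{-1}$, and it is monotone in time with derivative bounded away from zero. Hence
\begin{equation}\label{rho}
\int_0^T\rho^{-3}\,dt\lesssim\Theta^2.
\end{equation}
For $j$ in a cluster $J$, \eqref{mod2} becomes
\begin{equation}\label{CM}
\frac d{dt}M(Q_{c_j})=\gamma_J\sum_{k\in J\setminus\{j\}}\frac{\sigma_j\sigma_k}{x_{jk}^3}+O(\N^2+\Theta d^{-3}+\rho^{-3}),\qquad\gamma_J>0.
\end{equation}

\begin{proposition}\label{Psep}
If $\Theta$ is small enough, then $\int_0^Td^{-3}\,dt\lesssim\Theta$ and $\int_0^T\N^2\,dt\lesssim\Theta^2$.
\end{proposition}
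\begin{proof}
For a cluster $J$, let $J'=\{k:k,k+1\in J\}$ and
$$\Xi_J=\sum_{k\in J'}\sigma_k\sigma_{k+1}\sum_{i\in J,\ i\le k}\big(M(Q_{c_i})-M(Q_{c_i^0})\big)=O(\Theta).$$
The forces in \eqref{CM} are antisymmetric. So, up to the errors in \eqref{CM}, $\dot\Xi_J/\gamma_J$ equals
\begin{equation}\label{cut}
\sum_{k\in J'}\ \sum_{\substack{i,j\in J\\i\le k<j}}\frac{\sigma_k\sigma_{k+1}\sigma_i\sigma_j}{x_{ij}^3}\ \ge\ \sum_{k\in J'}x_{k,k+1}^{-3}-\sum_{\substack{i,j\in J\\j-i\ge2}}(j-i)\,x_{ij}^{-3}.
\end{equation}
If $j-i=m$, Jensen's inequality gives $x_{ij}^{-3}\le m^{-4}\sum_{k=i}^{j-1}x_{k,k+1}^{-3}$. Each $k$ occurs for at most $m$ pairs with $j-i=m$. Thus \eqref{cut} is at least
$$\Big(1-\sum_{m\ge2}m^{-2}\Big)\sum_{k\in J'}x_{k,k+1}^{-3}=\Big(2-\frac{\pi^2}6\Big)\sum_{k\in J'}x_{k,k+1}^{-3}.$$
Sum over the clusters, integrate in time, and use \eqref{rho}. This gives
$$\int_0^Td^{-3}\,dt\lesssim\Theta+\int_0^T\N^2\,dt+\Theta\int_0^Td^{-3}\,dt.$$
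We conclude with Proposition \ref{Pdecay} and $d^{-4}\le\Theta d^{-3}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{MT1}}
We may assume $\nu<\min_jc_j^0/2$ and take $A$ large compared with $1/\nu$. Under \eqref{near}, we have $\Theta\lesssim\delta$ for every $T$. By Proposition \ref{Psep}, $\N^2$ and $d^{-3}$ are integrable on $[0,\infty)$, and $\int_0^\infty d^{-3}\lesssim\delta$. By \eqref{mod1}, $\dot c_j$ is integrable, so $c_j(t)$ has a limit $c_j^+$. The function $d^{-3}$ is Lipschitz and integrable, so $d(t)\to\infty$.

Let $0<t_1<t_2$, and use in \eqref{vir} the weight
$$\mu(t,x)=\mu_A\big(x-\tfrac\nu2(t+t_2)\big)+\mu_A(\infty)\ge0.$$
By Lemma \ref{Lcomm}, the first two terms of \eqref{vir} are negative. By \eqref{Sob}, they absorb $\int\mu_x|\e|^{p+1}$ if $\delta$ is small. All the other terms are $O(\N^2+d^{-4})$, by \eqref{GN}, \eqref{wN} and \eqref{mod1}. Therefore
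$$\mu_A(\infty)\int_{x>\nu t_2}\e^2(t_2)\le\int\mu(t_1)\e^2(t_1)+C\int_{t_1}^\infty(\N^2+d^{-4})\,dt.$$
For fixed $t_1$, the first term on the right tends to zero as $t_2\to\infty$, by dominated convergence. Letting then $t_1\to\infty$, we obtain $\|\e(t)\|_{L^2(x>\nu t)}\to0$.

Since $x_j(t)-\nu t\to\infty$, this implies $\ell(t)\to0$. Then \eqref{mod1} gives $\dot x_j(t)\to c_j^+$.\qed

\section{Asymptotic stability in the subcritical case}
We prove Theorem \ref{MT2}. The existence of $u$ is shown in Appendix \ref{App}. At $t=0$, the decomposition \eqref{orth} holds, with $\|\e\|_{\h}+\sum|c_j-c_j^0|+d^{-1}\lesssim\alpha$. Let $[0,T]$ be an interval on which it holds with $\Theta\le\Theta_0$, where $\Theta_0$ is a small constant. We claim that
\begin{equation}\label{boot}
\Theta^2+\sup_{[0,T]}\|\e\|_{\h}^2\lesssim\alpha^{1/2}+\Theta^3.
\end{equation}
Since $\Theta$ is continuous in $T$, this implies that the decomposition is global, with $\Theta+\sup\|\e\|_{\h}\lesssim\alpha^{1/4}$. This gives \eqref{near} for $\alpha$ small.

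\smallskip\noindent\textbf{Step 1:} The parameters.

In a cluster $J$ with reference speed $c$, all the signs agree, and $\lambda_J=(Q_c,\Lambda Q_c)>0$. Let
$$\mathcal H=\frac12\sum_J\bigg(\lambda_J\sum_{j\in J}(c_j-c_j^0)^2+\gamma_J\sum_{j,k\in J,\ j<k}x_{jk}^{-2}\bigg).$$
By \eqref{mod1}, $\frac d{dt}M(Q_{c_j})=\lambda_J\dot c_j+O(\N^2+\Theta d^{-3})$ and $\dot x_j=c_j+O(\N+d^{-2})$. By \eqref{CM}, the main terms of $\dot{\mathcal H}$ cancel, and
$$|\dot{\mathcal H}|\lesssim\Theta(\N^2+\Theta d^{-3}+\rho^{-3})+d^{-3}(\N+d^{-2})\lesssim\Theta\N^2+\Theta^2d^{-3}+\Theta\rho^{-3}.$$
Proposition \ref{Psep} and \eqref{rho} give $\mathcal H\lesssim\alpha^2+\Theta^3$. The gaps between clusters increase, so $\rho\gtrsim\alpha^{-1}$. Hence
\begin{equation}\label{par}
\sum_j|c_j-c_j^0|^2+d^{-2}\lesssim\alpha^2+\Theta^3.
\end{equation}

\smallskip\noindent\textbf{Step 2:} A monotonicity formula.

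We adapt \cite{MMT}. Let $\theta=\frac12+\frac12\mu_A/\mu_A(\infty)$. For each $k$ with $c_k^0>c_{k+1}^0$, let
$$z_k(t)=\tfrac12(y_k+y_{k+1})+\tfrac12(c_k^0+c_{k+1}^0)t.$$
Then $|x_j(t)-z_k(t)|\gtrsim\alpha^{-1}+t$ for all $j$. With $g=g_A(\cdot-z_k)$, \eqref{Sob} gives
$$\int g^2|u|^{p+1}\lesssim\|gR\|_{H^1}^2+\Theta^{1/2}\|gu\|_{\h}^2,\qquad\|gR\|_{H^1}^2\lesssim(\alpha^{-1}+t)^{-3/2}.$$
By \eqref{Kato} and Lemma \ref{Lcomm}, $\frac d{dt}\int\theta(\cdot-z_k)u^2\le C(\alpha^{-1}+t)^{-3/2}$. Define
$$\Phi=c_n^0+\sum_k(c_k^0-c_{k+1}^0)\,\theta(\cdot-z_k),\qquad W(t)=E(u(t))+\frac12\int\Phi u^2.$$
Since the mass is conserved and $E(u(t))\le E(u_0)$, we obtain $W(t)\le W(0)+C\alpha^{1/2}$.

\smallskip\noindent\textbf{Step 3:} Coercivity.

We have $|\Phi-c_j^0|\lesssim\alpha^{1/2}\jb{x-x_j}^{1/2}$. Expand $W$ around $R$, using \eqref{orth} and the fact that $Q_c$ is a critical point of $E+cM$. With $W_0=\sum_j(E+c_j^0M)(Q_{c_j^0})$, we get
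\begin{multline*}
W=W_0+\frac12\Big(\big\||D|^{1/2}\e\big\|^2+\int(\Phi-f'(R))\e^2\Big)\\
+O\Big(\alpha^{1/2}+d^{-2}+\sum_j|c_j-c_j^0|^2+\Theta\|\e\|_{\h}^2\Big).
\end{multline*}
For $\alpha$ and $\Theta$ small, the quadratic form is bounded below by a positive multiple of $\|\e\|_{\h}^2$. Indeed, suppose this fails along a sequence with $\|\e\|_{\h}=1$. The weak limits $\psi_j$ of $\e(\cdot+x_j)$ are orthogonal to $Q_{c_j^0}$ and $Q'_{c_j^0}$, and lower semicontinuity gives $\sum_j(\LL_{c_j^0}\psi_j,\psi_j)\le0$. By Proposition \ref{P1}(4), all $\psi_j$ vanish. Then $\int f'(R)\e^2\to0$, which is impossible because $\Phi\ge c_n^0>0$.

Since $W(0)=W_0+O(\alpha^{1/2})$, Step 2 and \eqref{par} give $\|\e(t)\|_{\h}^2\lesssim\alpha^{1/2}+\Theta^3$. Together with \eqref{par} and Sobolev's inequality, this proves \eqref{boot}.\qed

\appendix
\section{Weak solutions}\label{App}
\begin{lemma}\label{Lweak}
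Let $u:[0,T]\to\h$ be weakly continuous and solve \eqref{CP} in the sense of distributions. If $2\le p\le4$, or if $u\in L^\infty([0,T]\times\R)$, then \eqref{Kato} holds.
\end{lemma}
\begin{proof}
We use the commutator argument of \cite{CET}. Let $\varrho_s$ be a standard mollifier supported in $[-s,s]$. Put $u_s=\varrho_s*u$ and $r_s=\varrho_s*f(u)-f(u_s)$. Then $u_s$ satisfies \eqref{Kato} with the additional term $2\int(\mu u_s)_xr_s$. All the other terms converge as $s\to0$, and $r_s\to0$ in $L^2$. So it suffices to show that
$$I(s)=\int_0^T\!\!\int|\partial_xu_s|\,|r_s|\,dx\,dt$$
tends to zero along a sequence $s\to0$.

Let $a_q(x)=\big(s^{-1}\int_{|h|<s}|u(x-h)-u(x)|^q\,dh\big)^{1/q}$. We have $|\partial_xu_s|\lesssim s^{-1}a_1$. Expanding $f$ at $u_s(x)$, the linear term averages out, so $|r_s|\lesssim|u_s|^{p-2}a_2^2+a_p^p$. Hence
$$\int|\partial_xu_s||r_s|\,dx\lesssim\|u_s\|_{L^\infty}^{p-2}\tau_3(s)+\tau_{p+1}(s),\qquad\tau_q(s)=s^{-1}\int a_q^q\,dx.$$
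The embedding $\h\subset B^{1/q}_{q,q}$, valid for $2\le q<\infty$, gives $\int_0^1\tau_q(s)\frac{ds}s\lesssim\|u\|_{\h}^q$. Moreover, $\|u_s\|_{L^\infty}\lesssim|\log s|^{1/2}\|u\|_{\h}$ for $s\le1/2$. Under either assumption, we therefore have $\|u_s\|_{L^\infty}^{p-2}\lesssim|\log s|$, and
$$\int_0^{1/2}\frac{I(s)}{s|\log s|}\,ds<\infty.$$
This forces $\liminf_{s\to0}I(s)=0$.
\end{proof}

Finally, let $2\le p<3$ and $u_0\in\h$. Let $\Pi_m$ be the projection on the frequencies $|\xi|\le m$, and solve
$$\partial_tu^m=\partial_x\big(|D|u^m-\Pi_mf(u^m)\big),\qquad u^m(0)=\Pi_mu_0.$$
This ordinary differential equation in $\Pi_mL^2$ conserves $M$ and $E$. By the Gagliardo-Nirenberg inequality, its solutions are global and uniformly bounded in $\h$. A subsequence converges, weakly in $\h$ for every $t$, to a weakly continuous distributional solution $u$ of \eqref{CP}.

By Lemma \ref{Lweak}, $u$ is a solution in our sense and conserves the mass. So the convergence is strong in $L^2$, and hence in $L^{p+1}$. Lower semicontinuity then gives $E(u(t))\le E(u_0)$.

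\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa \textbf{2} (1975).
\bibitem{BKV} R. Badreddine, R. Killip and M. Visan, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.
\bibitem{CET} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994).
\bibitem{CDM} S. Cuccagna, D. Del Santo and M. Maeda, \emph{The virial--Kato method and the asymptotic stability of solitons of the generalized Benjamin, Bona and Mahony equation}, arXiv:2610.41549.
\bibitem{CM} S. Cuccagna and M. Maeda, \emph{On stabilization at a soliton for generalized Korteweg--De Vries pure power equation for any power $p\in(1,5)$}, arXiv:2502.05579.
\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. \textbf{210} (2013).
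\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. \textbf{69} (2016).
\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.
\bibitem{GTT} S. Gustafson, H. Takaoka and T.-P. Tsai, \emph{Stability in $H^{1/2}$ of the sum of $K$ solitons for the Benjamin-Ono equation}, J. Math. Phys. \textbf{50} (2009).
\bibitem{J} J. Jendrej, \emph{Dynamics of strongly interacting unstable two-solitons for generalized Korteweg-de Vries equations}, arXiv:1802.06294.
\bibitem{KM} C. E. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin-Ono equation}, Rev. Mat. Iberoam. \textbf{25} (2009).
\bibitem{KMR} C. E. Kenig, Y. Martel and L. Robbiano, \emph{Local well-posedness and blow-up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin-Ono equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011).
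\bibitem{LW} Y. Lan and Z. Wang, \emph{Strongly interacting multi-solitons for generalized Benjamin-Ono equations}, arXiv:2204.02715.
\bibitem{Ma} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. \textbf{38} (2006).
\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. \textbf{341} (2008).
\bibitem{MM2} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. \textbf{183} (2011).
\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. \textbf{231} (2002).
\bibitem{MP} Y. Martel and D. Pilod, \emph{Construction of a minimal mass blow up solution of the modified Benjamin-Ono equation}, Math. Ann. \textbf{369} (2017).
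\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. \textbf{164} (1994).
\end{thebibliography}

\end{document}
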